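\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{lemma}[Teo]{Lemma}
\newtheorem{prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\newtheorem{Que}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[Teo]{Remark}

\title[Persistent Cantor singularities]{Persistent Cantor singularities of polyconvex minimizers from the plane to the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

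\begin{document}

\begin{abstract}
We construct a real-analytic, strongly polyconvex integrand on $2\times2$ matrices, with bounded Hessian, and polynomial boundary values on the disc, for which every minimizer fails to be differentiable on a Cantor set of positive Hausdorff dimension. The conclusion survives every small perturbation of the boundary values and every small perturbation of the integrand in a weighted uniform norm. Thus, already in the smallest vectorial dimensions, full regularity and generic regularity both fail, and so does the codimension two bound known for convex integrands. We end with some open questions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^m$ be open and let $f\in C^\infty(\R^{n\times m})$ have bounded second derivatives. We study the minimizers of
\begin{equation}\label{e:energy}
\mathbb E(u):=\int_\Omega f(Du)\,dx,\qquad u\in W^{1,2}(\Omega,\R^n).
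\end{equation}

\begin{Def}
A function on $\R^{n\times m}$ is \emph{polyconvex} (\emph{polyaffine}) if it is a convex (affine) function of the minors. It is \emph{strongly polyconvex} if it remains polyconvex after subtracting $c|X|^2$ for some $c>0$. A map is a \emph{local minimizer} in $\Omega$ if no perturbation with compact support in $\Omega$ lowers its energy.
\end{Def}

By the theorem of Evans \cite{Ev}, a local minimizer of a strongly polyconvex energy is smooth outside a closed null set. Minimality is essential: the Euler--Lagrange system can have Lipschitz solutions which are nowhere $C^1$ \cite{MSv,Sz}. De Lellis, De Philippis, Kirchheim and Tione \cite{DDKT} asked whether Evans' theorem extends to maps which are stationary for both inner and outer variations, and showed that the configurations behind those counterexamples do not occur in that setting. Here we address the underlying question of how large the singular set can be for the minimizers themselves.

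If $f$ is uniformly convex, the singular set has dimension at most $m-2$, and it is empty for $m=2$ \cite{Mor}. Singular minimizers exist for $m\ge3$, see \cite{Ne,SY,MS}. In the polyconvex case the general upper bound says only that the dimension is less than $m$. This was proved in \cite{KM} for Lipschitz minimizers and in \cite{DKMS} in general. Planar examples are hard to find because one-homogeneous solutions are linear \cite{Ph}. The first one was obtained recently by Guerra and Tione \cite{GT}. It is an explicit map from $\R^2$ to $\R^6$ with one singular point, whose gradient lies in the zero set of a nonnegative integrand.

This leaves three natural problems. Are minimizers smooth when $m=n=2$? Does the bound $m-2$ hold for polyconvex integrands? Can planar singularities be removed by perturbing the problem? Our result answers all three in the negative.

\begin{Teo}\label{t:main}
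There are a real-analytic strongly polyconvex $f:\R^{2\times2}\to\R$ with bounded Hessian, a polynomial map $u_0:\R^2\to\R^2$ and numbers $\omega,\alpha>0$ with the following property. Let $g:B_1\times\R^2\times\R^{2\times2}\to\R$ be a Carath\'eodory function and let $v_0\in W^{1,2}(B_1,\R^2)$, with
\[
|g(x,u,X)-f(X)|\le\omega(1+|X|^2),\qquad \|v_0-u_0\|_{W^{1,2}(B_1)}\le\omega .
\]
If $u$ minimizes $\int_{B_1}g(x,u,Du)\,dx$ in $v_0+W^{1,2}_0(B_1,\R^2)$, then there is a Cantor set $K\subset B_1$ with $\dim_{\mathcal H}K\ge\alpha$ such that $u$ is differentiable at no point of $K$.
\end{Teo}

Minimizers are continuous by \cite{GG}, and we always use the continuous representative. They exist whenever $g$ is quasiconvex in $X$, in particular for $g=f$.

\begin{Cor}\label{c:all}
For all $m,n\ge2$ there is a real-analytic strongly polyconvex integrand on $\R^{n\times m}$, with bounded Hessian, which has a local minimizer whose singular set has dimension at least $m-2+\alpha$.
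\end{Cor}

\begin{rem}
Minimizers of \eqref{e:energy} are stationary, so the theorem also limits what any regularity theory for the stationary points of \cite{DDKT} can achieve. The proof gives no explicit value of $\alpha$, and $f$ is not frame-indifferent.
\end{rem}

We never write down a singular solution. Instead we build a nonsmooth polyconvex $f_0$ whose minimizers $u=(k,y)$ must reproduce a certain shape at smaller and smaller scales. There are three ingredients.

\medskip

\noindent (a) The component $y$ follows a saddle-shaped solution $h$ of a scalar convex problem. Where the level sets of the scalar integrand are almost triangles, the gradient of \emph{every} such saddle stays comparable in size over a very long range of scales. We call these ranges necks.

\medskip

\noindent (b) Across a neck the slope of $k$ can be changed at no cost. We force it to walk along a finite directed graph. Along an edge, $h$ is read in coordinates of the form $z=Ax+a\,k(x)$, which produces a polyconvex, nonconvex integrand. After a closed walk these coordinates have been dilated, and this compensates the decay of $\nabla h$. The graph has a fork, which produces the Cantor set.

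\medskip

\noindent (c) A minimizer which is roughly in the required shape at one scale is much closer to it at the next. This strict improvement is what survives perturbation.

\medskip

Section \ref{s:scalar} treats the scalar problem and Section \ref{s:integrand} defines $f_0$. In Section \ref{s:main} we state (c) precisely, as Proposition \ref{p:step}, and deduce the results above. The proposition is proved in Section \ref{s:step}, up to a Lipschitz estimate which is left to the appendix. Section \ref{s:questions} lists some questions.

\section{A scalar problem with long necks}\label{s:scalar}

We write $Q(q)=|q|^2/2$ and denote by $q^\perp$ the counterclockwise rotation of $q\in\R^2$ by a right angle. A convex function $H$ on $\R^2$ is \emph{regular} if $DH$ is bi-Lipschitz, and $h$ is \emph{$H$-harmonic} if $\dv DH(\nabla h)=0$ weakly. We use the following classical facts, see \cite[Chapters 12--13]{GiT} and \cite[Chapter 16]{AIM}. They extend to nonsmooth regular $H$ by mollification.
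\begin{itemize}
\item $H$-harmonic functions obey the comparison principle and interior H\"older estimates for the gradient. The Dirichlet problem with smooth data on a smooth bounded domain has a solution which is $C^1$ up to the boundary.
\item The gradient is constant or an orientation-reversing quasiregular map, with distortion controlled by the ellipticity of $H$. In the second case it is open and discrete, and all its local indices are negative.
\end{itemize}

\begin{lemma}\label{l:neck}
There are $\beta\in(0,\frac1{20})$, numbers $\omega_\nu\to0$ and functions $G_\nu\in C_c^\infty(B_1)$, $\nu\in\mathbb N$, such that $G_\nu$ is constant on $B_{20\beta}$, $Q+G_\nu$ is a regular convex function, and the following holds. Let $h\in C^1(U)$ be $(Q+G_\nu)$-harmonic on $\{|\nabla h|>20\beta\}$, and let $\nabla h:U\to B_1$ be a homeomorphism. Then
\[
\diam\{|\nabla h|\le20\beta\}\le\omega_\nu\diam U .
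\]
\end{lemma}

The lemma reflects the existence of saddle-shaped polyhedral minimizing cones for crystalline energies, cf.\ \cite{Ta}. Its proof is at the end of the section.

\subsection{The function $H$}
Set $\mu=\beta^3/20$ and $c_\pm=\pm(\beta^3/2,0)$. The discs $B_{10\mu}(c_\pm)$ are disjoint and lie in $B_{\beta^3}$. Let $\Gamma$ be the bounded solution of
\[
\Gamma(q)=\sum_{l=0}^2\beta^{2l}G_\nu(\beta^{-l}q)+\mu^2\sum_\pm\Gamma\Big(\frac{q-c_\pm}\mu\Big),
\]
and put $H=Q+\Gamma$. By iteration, $\Gamma$ is a uniformly convergent series of rescaled copies of $G_\nu$ whose gradients have disjoint supports. Hence $H$ is convex and regular. Its ellipticity degenerates as $\nu\to\infty$, but constants denoted by $c,C$ never depend on $\nu$. We record three properties.
\begin{itemize}
\item[(H1)] $D^2H=\id$ on the open set $\mathcal A$ with components $\{|q|>1\}$, $\{\beta^l<|q|<20\beta^l\}$ for $l=1,2$, and $B_{20\beta^3}\setminus\bigcup_\pm\overline B_\mu(c_\pm)$.
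\item[(H2)] $H(c_\pm+\mu q)=\mu^2H(q)+\mu\,c_\pm\cdot q+\text{const}$ for $|q|\le10$.
\item[(H3)] $|\Gamma|+|D\Gamma|\le C$, because $H$ is convex and equals $Q$ outside $B_1$.
\end{itemize}
Let $\mathfrak b(q',q)=H(q')-H(q)-DH(q)\cdot(q'-q)$. By convexity,
\begin{equation}\label{e:gap}
\mathfrak b(q',q)\ge\ell^2/2\quad\text{if $D^2H=\id$ near a subsegment of $[q,q']$ of length $\ell$.}
\end{equation}
In particular
\begin{equation}\label{e:gap2}
\mathfrak b(q',q)\ge c|q'-q|^2\qquad\text{for all $q'$ and all $|q|\ge2$.}
\end{equation}

\subsection{Models}
Suppose that $h$ is $H$-harmonic and that $\nabla h$ is a homeomorphism onto a disc $B_{\rho_0}$ with $\rho_0\ge5$. Let $Z$ be its inverse and $U_\rho=Z(B_\rho)$. On each component of $\mathcal A\cap B_{\rho_0}$ the map $Z$ is antiholomorphic and injective, so Koebe's theorems apply \cite{Po}. On a fixed compact subset of a component, $|DZ|$ is comparable to the diameter of the image of any fixed circle in that component. The higher derivatives are bounded by a multiple of the same quantity, and the image of a fixed disc contains a disc of comparable radius about the image of its centre. All these bounds are independent of $h$ and $\nu$. We use them freely, for instance to get uniform Poincar\'e inequalities on images of annuli.

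Combining them with Lemma \ref{l:neck}, applied to the copies of $G_\nu$ in $\Gamma$, we find for $l=0,1,2$ a point $z_l$ and a radius $s_l$ with
\begin{equation}\label{e:necks}
\overline U_{10\beta^{l+1}}\subset B_{C\omega_\nu s_l}(z_l),\qquad B_{s_l}(z_l)\subset U_{2\beta^l}.
\end{equation}
In the same way, by (H2),
\begin{equation}\label{e:cores}
\diam\{|\nabla h-c_\pm|\le10\beta\mu\}\le\omega_\nu\diam U_{\beta^3}\qquad\text{for each sign.}
\end{equation}

\begin{Def}
A \emph{model} is an $H$-harmonic function whose gradient is a homeomorphism onto $B_{10}$. Its \emph{size} is $\diam U_8$.
\end{Def}

\begin{lemma}\label{l:models}
Fix $\nu$.
\begin{itemize}
\item[(i)] Every sequence of models of size $1$ with $Z(0)=0$ and $h(0)=0$ has a subsequence for which $Z$, $h$ and $\nabla h$ converge locally uniformly to those of a model.
\item[(ii)] There are a model and a round disc $D$ with $\overline U_3\subset D\subset U_5$.
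\end{itemize}
\end{lemma}

\begin{proof}
(i) The maps $Z$ have uniformly bounded distortion. They are locally bounded, by Koebe's theorem, and $\diam Z(B_8)=1$. A subsequence therefore converges to a homeomorphism of bounded distortion. The inverses converge as well, and the equation passes to the limit.

(ii) Let $h_\rho$ be $H$-harmonic in $B_\rho$ with boundary values $\frac12\operatorname{Re}z^2$. The functions $\rho^{-2}h_\rho(\rho\,\cdot)$ are harmonic for $\rho^{-2}H(\rho\,\cdot)$, which has the ellipticity of $H$ and tends to $Q$. So they converge in $C^1_{loc}(B_1)$ to $\frac12\operatorname{Re}z^2$ as $\rho\to\infty$. By degree theory, for large $\rho$ the gradient of $h_\rho$ maps an open set homeomorphically onto $B_{\rho/2}$.

Up to similarities of the target and a subsequence, the conjugates of the inverses converge to a univalent function on $\{|q|>1\}$. This function maps circles to positively oriented curves, so it has a pole at infinity and we can normalize it as $q+\sum_{l\ge1}b_lq^{-l}$. By the area theorem $\sum l|b_l|^2\le1$, and thus it differs from $q$ by less than $\frac12$ for $|q|\ge3$. The circle of radius $4$ therefore separates the images of $\partial B_3$ and $\partial B_5$. The same holds for $h_\rho$ with $\rho$ large.
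\end{proof}

\subsection{Proof of Lemma \ref{l:neck}}
Let $T$ be the triangle whose vertices are the cube roots of unity. Take convex bodies $T\subset T_\nu\subset B_2$ with smooth, positively curved boundaries, converging to $T$. Their gauges $N=N_\nu$ satisfy $|q|/2\le N(q)\le2|q|$. Fix a smooth, radial, regular convex function $P$ which equals $5|q|^2$ near $0$ and $5|q|^2+\text{const}$ near infinity, and which satisfies $0\le P\le1$ on $B_8$ and $P\ge4|q|^2$ outside $B_9$.

Let $H_\nu$ be the regularized maximum of $P$ and $N^2-6$, equal to the maximum where these differ by at least $1$. It is smooth, convex and regular. It equals $P$ on $B_1$ and outside $B_9$, and it equals $N^2-6$ near $\{3\le N\le4\}$. After a rescaling and the addition of a constant, both independent of $\nu$, it takes the form $Q+G_\nu$. We choose $\beta$ so that $B_{20\beta}$ corresponds to a subset of $B_1$ on which $P=5|q|^2$, and we continue in the unscaled variables.

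Parametrize $\partial T_\nu$ counterclockwise by $\gamma(t)$, and set $\gamma^*=DN(\gamma)$ and $\tau=(\gamma^*)^\perp$. Then $\gamma\cdot\gamma^*=1$ and
\[
\dot\gamma=a\tau,\qquad\dot\gamma^*=b\gamma^\perp,\qquad a,b>0,\qquad\oint(a+b)\,dt\le C .
\]
At $q=\rho\gamma(t)$ we have $\cof D^2(N^2/2)=\tau\otimes\tau+\frac ba\gamma\otimes\gamma$. The inverse $Z$ of $\nabla h$ has a symmetric differential $M$ with $\cof D^2H_\nu:M=0$, so it is smooth near $\{3\le N\le4\}$. Since $\det(\gamma,\tau)=1$, the equation gives
\[
-\det M=(\gamma\cdot M\tau)^2+\frac ab(\tau\cdot M\tau)^2 .
\]
For $3\le\rho\le4$ let $A(\rho)=|Z(\{N<\rho\})|$ and $z(t)=Z(\rho\gamma(t))$. As $\dot z=\rho aM\tau$ and $dq=\rho a\,d\rho\,dt$,
\[
E:=\rho A'(\rho)=\oint\Big(\frac{(\gamma\cdot\dot z)^2}a+\frac{(\tau\cdot\dot z)^2}b\Big)dt .
\]
Moreover $\dot z=(\gamma\cdot\dot z)\gamma^*+(\tau\cdot\dot z)\gamma^\perp$, so the curve $z$ has length at most $C\sqrt E$. Translate it so that it passes through $0$.

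Split $\partial T_\nu$ into six consecutive arcs, in such a way that as $\nu\to\infty$ the odd arcs shrink to the vertices of $T$, while on the even arcs $\gamma^*$ converges uniformly to normals of the sides. Then $\int a\to0$ on the odd arcs and $\int b\to0$ on the even ones. By the Cauchy--Schwarz inequality, on the $j$-th arc $\dot z$ is parallel to a fixed line, up to an error $o(\sqrt E)$ in $L^1$. This line is spanned by the limit of $\gamma^\perp$ for odd $j$ and by the limit of $\gamma^*$ for even $j$. Starting from the vertex $1$, the six lines have inclinations $90^\circ,60^\circ,30^\circ,0^\circ,-30^\circ,-60^\circ$.

Choose unit normals $n_j$ to these lines which turn by $-\pi/6$ at each step. The $j$-th piece of $z$ stays within $o(\sqrt E)$ of a line $\{z\cdot n_j=p_j\}$. Hence the signed area $\frac12\oint\det(z,\dot z)$ equals, up to $o(E)$, that of the closed hexagon running along these six lines, namely
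\[
2\Big(\cos\frac\pi6\sum_{j=1}^6p_j^2-\sum_{j=1}^6p_jp_{j+1}\Big),\qquad p_7:=-p_1 .
\]
This is nonnegative, since the form $\sum p_jp_{j+1}$ has eigenvalues $\cos\frac{(2l+1)\pi}6$. On the other hand $Z$ reverses orientation, so the signed area is $-A(\rho)$. We conclude that $A(\rho)\le o(1)\rho A'(\rho)$, uniformly in $\rho\in[3,4]$ and in $h$.

Integrating, we get $A(7/2)\le o(1)A(4)$. So for some $\rho\in[3,7/2]$ we have $E\le o(1)A(4)$, and the corresponding curve has length $o(1)\diam U$. It encloses $Z(B_1)$, which proves the lemma. \qed

\section{The integrand}\label{s:integrand}

From now on $X=(\xi,Y)$ is the matrix with rows $\xi,Y\in\R^2$. If $u=(k,y)$, then $Du=(\nabla k,\nabla y)$.

\subsection{A directed graph}
Consider the five slopes
\[
\xi_0=(0,0),\quad\xi_1=(1,0),\quad\xi_2=(1,1),\quad\xi_3=(0,1),\quad\xi_4=(\tfrac12,\tfrac12)
\]
and the six directed edges $01,\,12,\,23,\,30,\,24,\,40$. In what follows $e=ij$ is an edge from $i$ to $j$. We set $c_{24}=c_-$, and $c_e=c_+$ for the other edges.

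Let $\Phi_4=0$ and $\Phi_i=\frac12$ for $i\le3$. The points $(\xi_i,\Phi_i)$ are the vertices of an inverted pyramid, and our edges are among its edges. Hence there are affine functions $\psi_i,\psi_e$ on $\R^2$ and $c_0>0$ such that
\begin{equation}\label{e:expose}
\begin{aligned}
&\psi_i(\xi_i)=\Phi_i,&&\psi_i(\xi_l)+2c_0|\xi_l-\xi_i|\le\Phi_l\quad\text{for all }l,\\
&\psi_e(\xi_l)=\Phi_l\ \text{ for }l=i,j,\qquad&&\psi_e(\xi_l)<\Phi_l\quad\text{for }l\ne i,j.
\end{aligned}
\end{equation}
Next let
\[
M_0=\id,\qquad M_1=\diag(\mu^{-3},\mu),\qquad M_2=\mu^{-2}\id,\qquad M_3=M_4=\mu^{-1}\id .
\]
For every edge,
\begin{equation}\label{e:holonomy}
M_j=\mu M_i+a_e\otimes(\xi_j-\xi_i),
\end{equation}
where $a_{01}=(\mu^{-3}-\mu,0)$, $a_{12}=(0,\mu^{-2}-\mu^2)$ and $a_e=0$ otherwise. This is the compensation mentioned in the introduction: a factor $\mu$ is lost along each edge, and yet both cycles close up. Set
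\[
A_e(\xi)=\mu M_i+a_e\otimes(\xi-\xi_i),\qquad J_e(\xi)=\det A_e(\xi).
\]
Let $\Sigma_\delta$ be the closed $\delta$-neighbourhood of $[0,1]^2$. The affine functions $J_e$ are positive on $[0,1]^2$, and we fix $\delta>0$ so that they are positive on $\Sigma_{3\delta}$.

Finally, we choose $Y_i,s_i\in\R^2$ and $m_e\in\R$ such that, with $Y_e:=Y_i+M_ic_e$,
\begin{equation}\label{e:offsets}
Y_j=Y_e+m_e(\xi_j-\xi_i),\qquad s_j-s_i-(\det M_i)M_i^{-1}c_e\perp\xi_j-\xi_i
\end{equation}
for every edge. To do so, first solve the conditions on the edges $24$ and $40$. The two edges at the vertex $1$ have independent directions, so their conditions can be met by the choice of $Y_1$ and $s_1$. The same holds at the vertex $3$.

\subsection{Energies attached to vertices and edges}
Introduce the coordinates
\begin{gather*}
q_i(Y)=M_i^{-1}(Y-Y_i),\qquad q_e(Y)=\mu^{-1}(q_i(Y)-c_e),\\
\zeta_e(X)=A_e(\xi)^{-T}\big(Y-Y_e-m_e(\xi-\xi_i)\big).
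\end{gather*}
By \eqref{e:holonomy} and \eqref{e:offsets}, $\zeta_e(\xi_i,Y)=q_e(Y)$ and $\zeta_e(\xi_j,Y)=q_j(Y)$. Define
\[
F_i(Y)=(\det M_i)H(q_i(Y))+s_i\cdot Y,\qquad F_e(X)=J_e(\xi)H(\zeta_e(X))+N_e(X),
\]
where $N_e(X)=s_j\cdot Y+p_e\det(\xi-\xi_j,Y)+\sigma_e\cdot(\xi-\xi_j)$. By (H2) and \eqref{e:offsets} we can choose $p_e\in\R$ and $\sigma_e\in\R^2$, bounded independently of $\nu$, so that
\begin{equation}\label{e:match}
F_e(\xi_j,Y)=F_j(Y)\ \text{ for all }Y,\qquad F_e(\xi_i,Y)=F_i(Y)\ \text{ if }|q_e(Y)|\le10 .
\end{equation}
The corresponding supporting functions are
\begin{align*}
L_{i,Y'}(Y)&=F_i(Y')+DF_i(Y')\cdot(Y-Y'),\\
L_{e,q}(X)&=J_e(\xi)\big[H(q)+DH(q)\cdot(\zeta_e(X)-q)\big]+N_e(X).
\end{align*}
Since $J_e$ and the components of $J_e\zeta_e$ are polyaffine, $L_{e,q}$ is polyaffine on all of $\R^{2\times2}$. For $|q|<10$ and $X$ in a fixed bounded set, \eqref{e:match} and (H3) give
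\begin{equation}\label{e:compare}
\begin{aligned}
|L_{e,q}(X)-L_{i,Y'}(Y)|&\le C|\xi-\xi_i|&&\text{if }q_e(Y')=q,\\
|L_{e,q}(X)-L_{j,Y'}(Y)|&\le C|\xi-\xi_j|&&\text{if }q_j(Y')=q.
\end{aligned}
\end{equation}

\subsection{Definition of $f_0$}
For each vertex $i$ we define three sets, where $e$ ranges over the edges leaving $i$:
\begin{gather*}
\mathcal P_i=\{|q_i|\le2\beta^2\}\setminus\bigcup_e\{|q_e|<10\beta\},\\
\mathcal R_i=\mathcal P_i\setminus\bigcup_e\{5<|q_e|<7\},\qquad
\mathcal O_i=\bigcup_e\{2\le|q_e|\le9\}\subset\mathcal P_i .
\end{gather*}
Given $\kappa,\eta_0\in(0,1)$ and $S\ge1$, set $\varphi(\xi)=\frac12(|\xi|-\eta_0)_+^2$. Let $f_1$ be the supremum, over all vertices $i$ and all edges $e=ij$, of the functions
\begin{align}
&S\psi_i(\xi)+L_{i,Y'}(Y)+\varphi(\xi-\xi_i)+c_0S\,\mathbf 1_{\mathcal R_i}(Y')|\xi-\xi_i|+\kappa\mathbf 1_{\mathcal O_i}(Y')|Y-Y'|^2,\label{e:a}\\
&S\psi_e(\xi)+L_{e,q}(X)+\kappa\mathbf 1_{\{|q|\le2\beta^2\}}|\xi-\xi_j|,\label{e:b}
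\end{align}
where $Y'\in\mathcal P_i$ and $10\beta^3\le|q|\le2$. Thus the first row is held rigidly at $\xi_i$ when the second lies in $\mathcal R_i$, while it has a little free play on the annuli $\{5<|q_e|<7\}$. Taking $Y'\in\mathcal R_i$ in \eqref{e:a}, we obtain the crude bound
\begin{equation}\label{e:crude}
f_1(X)\ge S\psi_i(\xi)+c_0S|\xi-\xi_i|-C(1+|Y|)\qquad\text{for every vertex }i.
\end{equation}

Let $\mathcal D=\Sigma_\delta\times\overline B_R$ and $d(X)=\dist(X,\mathcal D)$. The radius $R$ is large in terms of the data of the graph. In particular we ask that $X\in\mathcal D$ whenever $\xi\in\Sigma_\delta$ and $|\zeta_e(X)|\le10$ for some $e$. For $\Lambda\ge1$ we define
\[
f_0(X)=\max\big\{f_1(X)+\Lambda\big(d(X)+d(X)^2\big),\ \Lambda'(|X|^2-\Lambda')\big\},
\]
with $\Lambda'$ so large that $f_0=f_1$ on $\mathcal D$ and $f_0=\Lambda'(|X|^2-\Lambda')$ outside a bounded set. The function $f_0$ is polyconvex, and
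\begin{equation}\label{e:growth}
C_0^{-1}|X|^2-C_0\le f_0(X)\le C_0(1+|X|^2),\qquad|Df_0(X)|\le C_0(1+|X|),
\end{equation}
where $\Lambda'$ and $C_0$ do not depend on $\eta_0$ or $\nu$.

The definition provides lower bounds for $f_0$. The next lemma gives matching upper bounds.

\begin{lemma}\label{l:upper}
Let $\kappa$ be small, $S$ large and $0<t\le\frac14$. There is $\eta\in(0,\delta)$, independent of $\Lambda$, $\eta_0$ and $\nu$, such that the following hold for every vertex $i$ and every edge $e$ leaving $i$.
\begin{itemize}
\item[(i)] If $|Y|\le R$, then $f_0(\xi_i,Y)\le S\Phi_i+F_i(Y)+2\kappa$. The term $2\kappa$ can be dropped if $|q_{e'}(Y)|\ge9\beta^2$ for all $e'$ leaving $i$.
\item[(ii)] If $|\xi-\xi_i|\le\eta$ and $10\beta^2\le|\zeta_e(X)|\le2\beta$, then $f_0(X)\le S\psi_e(\xi)+F_e(X)$.
\item[(iii)] If $|\xi-\xi_i|\le\eta$ and $5+t\le|q_e(Y)|\le7-t$, then $f_0(X)=S\psi_i(\xi)+\varphi(\xi-\xi_i)+F_i(Y)$.
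\end{itemize}
\end{lemma}

\begin{proof}
All these matrices lie in $\mathcal D$, so we have to bound the functions \eqref{e:a} and \eqref{e:b}. We first evaluate them at $(\xi_i,Y)$. Those attached to another vertex, or to an edge not containing $i$, are at most $S\Phi_i-cS+C$ by \eqref{e:expose}. For large $S$ this is below $S\Phi_i+F_i(Y)-1$. By \eqref{e:match}, each remaining function has the value
\[
S\Phi_i+F_i(Y)-b+(\text{its $\kappa$-term}),\qquad b=(\det M_i)\,\mathfrak b\big(q_i(Y),q_i(Y')\big)\ge0,
\]
for some base point $Y'$. In \eqref{e:a} the $\kappa$-term is at most $b/2$ for small $\kappa$. This follows from \eqref{e:gap}, because $D^2H=\id$ on a fixed neighbourhood of $q_i(\mathcal O_i)$ and $|Y|\le R$. In \eqref{e:b} the $\kappa$-term vanishes unless the edge, say $e'$, leaves $i$ and $|q_{e'}(Y')|\le2\beta^2$. In that case it is at most $2\kappa$. If moreover $|q_{e'}(Y)|\ge9\beta^2$, then $b\ge c$ by (H1), (H2) and \eqref{e:gap}, and the $\kappa$-term is again at most $b/2$. This proves (i).

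In the setting of (ii), the functions \eqref{e:b} attached to $e$ are at most $S\psi_e+F_e$. Indeed $F_e-L_{e,q}=J_e\,\mathfrak b(\zeta_e,q)$ is nonnegative, and it is at least $c$ if $|q|\le2\beta^2$. All the other functions under consideration have base points with $|q_e(Y')|\ge10\beta$, while $9\beta^2\le|q_e(Y)|\le3\beta$ for small $\eta$. So $b\ge c$, and at $(\xi_i,Y)$ they lie below $S\Phi_i+F_i(Y)$ by a fixed amount. Passing from $\xi_i$ to $\xi$ changes each function involved by at most $CS\eta$, and (ii) follows.

In the setting of (iii), the functions \eqref{e:a} attached to $i$ with $Y'\notin\mathcal R_i$ are at most the right hand side, with equality for $Y'=Y$. All other base points satisfy $|q_e(Y')|\notin(5,7)$. Hence $b\ge ct^2$ for them, and we conclude as before.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{Trapped maps}
A \emph{profile of type $e=ij$} is a map
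\[
p(x)=\big(\xi_i\cdot x,\ Y_e\cdot x+h(\mu M_ix)\big)+\text{const},
\]
where $h$ is a model. Its size $r$ is that of $h$, and we write $\Omega_\rho=(\mu M_i)^{-1}U_\rho$. Note that $q_e(\nabla p^2(x))=\nabla h(\mu M_ix)$. By the Koebe bounds we can fix $\theta>0$ and $t\in(0,\frac14]$, independent of $\nu$, such that for every profile:
\begin{itemize}
\item $\dist(\partial\Omega_6,\partial\Omega_{13/2})\ge\theta r$;
\item each point of $\partial\Omega_{7-2t}$ is joined to $\partial\Omega_7$ by a curve in $\overline\Omega_7\setminus\Omega_6$ of length at most $\theta r/4$.
\end{itemize}

\begin{Def}\label{d:trap}
Let $\eps>0$. A continuous map $u=(k,y)$, defined on $\Omega_8$, is \emph{trapped} by $p$ if
\[
|u-p|\le\eps r\ \text{ on }\Omega_8\setminus\Omega_4,\qquad|k-p^1|\le\theta\eta_0r\ \text{ on }\partial\Omega_{7-2t}.
\]
It is \emph{strictly trapped} if these inequalities hold with the right hand sides halved.
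\end{Def}

\begin{prop}\label{p:step}
The parameters can be chosen, with $\eps$ as small as we wish, so that the following holds. Let $p$ be a profile of type $e=ij$ and size $r$. Assume that either
\begin{itemize}
\item[(A)] $u$ is a local minimizer of $\int f_0(Du)$ in $\Omega_8$ and is trapped by $p$, or
\item[(B)] $u$ minimizes $\int_Df_0(Du)$ in $p+W_0^{1,2}(D,\R^2)$, where $D$ is a disc with $\overline\Omega_3\subset D\subset\Omega_5$.
\end{itemize}
Then for each edge $e'$ leaving $j$ there is a profile $p'$ of type $e'$ and size at most $r/2$ which strictly traps $u$. The corresponding sets $\Omega'_{10}$ are contained in $\Omega_3$, and they are disjoint for different $e'$.
\end{prop}

We assume the proposition for now and fix all parameters, including $\nu$.

\subsection{Perturbation}
Call a Carath\'eodory integrand $g$ \emph{$\omega$-close} if $|g(x,u,X)-f_0(X)|\le\omega(1+|X|^2)$. This class is invariant under translations of $x$ and $u$ and under their simultaneous dilation.

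\begin{lemma}\label{l:perturb}
There are $\omega_0,\vartheta>0$ such that the following hold for all $\omega_0$-close $g$.
\begin{itemize}
\item[(i)] If a local minimizer of $\int g$ in $\Omega_8$ is trapped by a profile of size $r$, then the conclusion of Proposition \ref{p:step} holds with ``traps'' in place of ``strictly traps'', and the new sizes are at least $\vartheta r$.
\item[(ii)] There is a Lipschitz map $p_0$ such that every minimizer of $\int_{B_1}g$ in $v_0+W^{1,2}_0$, with $\|v_0-p_0\|_{W^{1,2}(B_1)}\le\omega_0$, is trapped by a profile with $\Omega_8\subset B_1$.
\end{itemize}
\end{lemma}

\begin{proof}
If (i) fails, there are counterexamples $g_l,u_l,p_l$ for $\omega_0=\vartheta=1/l$. We may assume that all $p_l$ have the same type and size $1$. After translations, Lemma \ref{l:models}(i) lets us assume that they converge to a profile $p$.

The maps $u_l$ are bounded on the annuli of Definition \ref{d:trap}. By \eqref{e:growth} and Caccioppoli's inequality their energies are locally bounded there. Comparing $u_l$ with a map which is cut off to zero across the annulus, we bound the energies inside as well. By the higher integrability theorem of \cite{GG}, which only uses quadratic growth and coercivity, $u_l$ is bounded in $W^{1,s}_{loc}(\Omega_8)$ for some $s>2$. A subsequence therefore converges, weakly and locally uniformly, to a map $u$ trapped by $p$.

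This $u$ is a local minimizer for $f_0$. Indeed $\int f_0$ is weakly lower semicontinuous, and any competitor for $u$ can be joined to $u_l$ across a thin layer, at a cost which is small by the equi-integrability of $|Du_l|^2$. Proposition \ref{p:step}(A) yields profiles which strictly trap $u$. They trap $u_l$ for large $l$, a contradiction.

For (ii), use Lemma \ref{l:models}(ii) and $M_0=\id$ to find a profile $p_0$ of type $01$ with $\overline\Omega_3\subset B_1\subset\Omega_5$. As the integrands tend to $f_0$ and the boundary data tend to $p_0$, minimizers subconverge, weakly in $W^{1,2}$ and locally uniformly, to a minimizer of $\int_{B_1}f_0$ with boundary values $p_0$. We conclude as before, by Proposition \ref{p:step}(B).
\end{proof}

\subsection{Conclusion}
Let $f$ be the sum of $s|X|^2$ and the convolution of $f_0$ with a Gaussian of variance $s$. Averages of translates of a polyconvex function are polyconvex, so $f$ is strongly polyconvex. Since $f_0$ is a quadratic polynomial plus a compactly supported Lipschitz function, $f$ is real-analytic and has bounded Hessian. For small $s$ it is $(\omega_0/2)$-close. Let $u_0$ be a polynomial map with $\|u_0-p_0\|_{W^{1,2}(B_1)}\le\omega_0/2$, and set $\omega=\omega_0/2$.

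Let $u$ be as in Theorem \ref{t:main}. Lemma \ref{l:perturb}(ii) gives a profile which traps $u$, of some size $r_0$. Iterating Lemma \ref{l:perturb}(i), we obtain a tree of such profiles. Every walk in the graph meets the fork at the vertex $2$ once every four steps. So generation $4l$ consists of $2^l$ profiles, with sizes between $\vartheta^{4l}r_0$ and $2^{-4l}r_0$ and with disjoint sets $\Omega_8$. Their sets $\overline\Omega_3$ have mutual distances at least $c\vartheta^{4l}r_0$. Let $K_l$ be the union of these sets and let $K=\bigcap_lK_l$. This is a Cantor set. The probability measure on $K$ which gives mass $2^{-l}$ to each piece of $K_l$ shows, by the mass distribution principle, that
\[
\dim_{\mathcal H}K\ge\alpha:=\frac{\log2}{4\log(1/\vartheta)} .
\]

Suppose that $u$ is differentiable at some $x\in K$. Then there are profiles of sizes $r\to0$ which are within $(\eps+o(1))r$ of an affine map on $\Omega_8\setminus\Omega_4$. But a model of size $r$ is harmonic on $U_8\setminus U_4$, with $|D^2h|\ge c/r$. Its distance from the affine functions on that set is therefore at least $cr$. This is a contradiction if $\eps$ was chosen small. \qed

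\subsection{Proof of Corollary \ref{c:all}}
Let $X'$ be the upper left $2\times2$ block of $X\in\R^{n\times m}$, and take the integrand $f(X')+|X|^2-|X'|^2$. Let $u$ be a minimizer from Theorem \ref{t:main} with $g=f$. By Fubini's theorem $(u(x_1,x_2),0)$ is a local minimizer in $B_1\times\R^{m-2}$, and it is singular on $K\times\R^{m-2}$. \qed

\section{Proof of Proposition \ref{p:step}}\label{s:step}

\subsection{Three lemmas}
The first lemma is a Lipschitz estimate in the spirit of \cite{CE}. It is proved in the appendix. The point is that its constants do not depend on $\eta_0$.

\begin{lemma}\label{l:lip}
For every $L\ge1$ there are $\eps_0,C_1>0$ with the following property. Let $0\le\eta_0\le\eps'\le\eps_0$, and let $G(X)=\varphi(\xi)+\frac12Y\cdot\Theta Y$, with $\Theta$ symmetric and $L^{-1}\le\Theta\le L$. Let $g$ be a locally Lipschitz function with
\[
g=G\ \text{ on }\{|X|\le1/L\},\qquad g(X)\ge|X|^2/L\ \text{ and }\ |Dg(X)|\le L|X|\ \text{ on }\{|X|\ge1/L\}.
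\]
If $u$ is a local minimizer of $\int g(Du)$ in $B_r$ and $|u|\le\eps'r$, then $|Du|\le C_1\eps'$ a.e.\ in $B_{r/2}$.
\end{lemma}

The second is a scalar form of M\"uller's sharp truncation theorem \cite{Mu}. We write $\mathcal M$ for the Hardy--Littlewood maximal operator.

\begin{lemma}\label{l:trunc}
Let $\Sigma\subset\R^2$ be compact and convex, and let $\delta>0$. There is $\lambda>0$ such that every $k\in W^{1,1}_{loc}(\R^2)$ agrees a.e.\ on $\{\mathcal M(\dist(\nabla k,\Sigma))\le\lambda\}$ with a Lipschitz function $\bar k$ satisfying $\dist(\nabla\bar k,\Sigma)\le\delta$.
\end{lemma}

\begin{proof}
Let $\mathsf s$ be the support function of $\Sigma$, and let $x,x'$ be Lebesgue points of $k$ in the given set. Average the fundamental theorem of calculus over the broken lines from $x'$ to $x$ whose corner lies within $\rho|x-x'|$ of the midpoint. This gives
\[
k(x)-k(x')\le\mathsf s(x-x')+\big(C\rho+C(\rho)\lambda\big)|x-x'| .
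\]
Choose $\rho$ and then $\lambda$ so that the bracket is at most $\delta$. Now let $\bar k(x)$ be the infimum of $k(x')+\mathsf s(x-x')+\delta|x-x'|$ over all such $x'$.
\end{proof}

The third is the elementary building block of convex integration, cf.\ \cite{MSv}.

\begin{lemma}\label{l:lens}
Let $b\in\R^2$ and $\eta>0$. For every disc $B_s(x_0)$ there is a Lipschitz function $\phi$, vanishing outside the disc, such that $\nabla\phi\in\overline B_\eta\cup\{b\}$ a.e.\ and $\phi(x)=b\cdot(x-x_0)$ for $|x-x_0|\le\eta s/(\eta+|b|)$.
\end{lemma}

\begin{proof}
Take the median of the three numbers $b\cdot(x-x_0)$ and $\pm\eta(s-|x-x_0|)_+$.
\end{proof}

\subsection{Conventions}
The data of the graph and the numbers $\delta,R,\theta,t$ are fixed first. Constants $c,C$ depend only on these. The other parameters are chosen in the order
\[
\kappa,\qquad S,\qquad\eta\text{ and }\Lambda,\qquad\eps,\qquad\eta_0,\qquad\nu .
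\]
Constants $C'$ may also depend on $\kappa,S,\eta,\Lambda$. The symbol $o(\cdot)$ refers to $\nu\to\infty$ and is uniform in $u$ and $p$. We normalize $r=1$, take the constant in $p$ to be zero, and assume $|h|\le C$ on $U_8$. We write $z^0(x)=\mu M_ix$.

\subsection{Reduction to exact boundary values}
We claim that there is an $H$-harmonic $h^0\in C^1(\overline U_6)$ with the following properties, where
\[
p^0(x)=\big(\xi_i\cdot x,\ Y_e\cdot x+h^0(z^0(x))\big).
\]
\begin{itemize}
\item[(R1)] The second components of $u$ and $p^0$ agree on $\partial\Omega_6$.
\item[(R2)] $|\nabla h^0|<7$, each point of $B_5$ has exactly one preimage under $\nabla h^0$, and $|\nabla h^0-\nabla h|\le\frac1{10}$ on $U_5\setminus U_2$.
\item[(R3)] If $v$ is Lipschitz and equals $p^0$ outside $\{|\nabla h^0\circ z^0|<1\}$, then
\[
\int_{\Omega_6}\big(f_0(Du)-S\psi_i(\nabla u^1)\big)\le\int_{\Omega_6}\big(f_0(Dv)-S\psi_i(\nabla v^1)\big).
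\]
\item[(R4)] $u|_{\Omega_6}$ has an extension to $\R^2$ whose gradient lies in $\mathcal D$ outside $\Omega_{11/2}$.
\end{itemize}
In case (B) we extend $u$ by $p$ and take $h^0=h$. Then (R1)--(R3) are clear, and (R4) is proved as below.

Consider case (A), and write $u=(k,y)$. Let $x_0\in\overline\Omega_{7-2t}\setminus\Omega_{5+2t}$ and $Dp(x_0)=(\xi_i,Y')$. By Lemma \ref{l:upper}(iii), \eqref{e:a} and \eqref{e:growth}, the function $f_0-S\psi_i-L_{i,Y'}$, recentred at $Dp(x_0)$, satisfies the hypotheses of Lemma \ref{l:lip} with $L\le C'$. On $B_{\sqrt\eps}(x_0)$ the map $u$ is within $C\eps$ of the affine map tangent to $p$ at $x_0$. Therefore
\begin{equation}\label{e:collar}
|Du-Dp|\le C'\sqrt\eps\qquad\text{on }\Omega_{7-2t}\setminus\Omega_{5+2t}.
\end{equation}
For small $\eps$, on this annulus $Du$ stays well inside the region of Lemma \ref{l:upper}(iii). To obtain (R4), interpolate between $u$ and $(\xi_i\cdot x,Y_e\cdot x)$ across $\Omega_{13/2}\setminus\Omega_6$ with a cutoff function. The first row of the gradient stays within $C'\sqrt\eps$ of $\xi_i$, and the second is bounded by a constant which depends only on the graph. We take $R$ larger than this constant.

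By Lemma \ref{l:upper}(iii) and (H1), $w=(y-p^2)\circ(z^0)^{-1}$ is harmonic on $U_{13/2}\setminus\overline U_{11/2}$. As $|w|\le\eps$, its $C^3$ norm near $\partial U_6$ is at most $C\eps$. Let $h^0$ be $H$-harmonic in $U_6$ with boundary values $h+w$. Then (R1) holds, and $|h^0-h|\le\eps$ by comparison.

Let $w_\pm$ be harmonic in $U_6\setminus\overline U_5$, equal to $w$ on $\partial U_6$ and to $\pm\eps$ on $\partial U_5$. Then $|\nabla w_\pm|\le C\eps$, so the functions $h+w_\pm$ are $H$-harmonic, and they bound $h^0$ from above and below. Hence $|\nabla h^0-\nabla h|\le C\eps$ on $\partial U_6$. Thus $\nabla h^0$ has degree $-1$ at the points of $B_5$ and degree $0$ outside $B_7$. Since all its local indices are negative, the first two assertions of (R2) follow. The third follows as in \eqref{e:collar}, by \eqref{e:gap2} and Lemma \ref{l:lip}, applied to the map $(0,h^0)$ and the integrand $Q(\xi)+H(Y)$.

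It remains to prove (R3), and this is where the free play of the first row is used. On $\Omega_{7-2t}\setminus\Omega_6$ replace $k-\xi_i\cdot x$ by the median of itself and $\pm\eta_0\dist(x,\Omega_6)$. By Definition \ref{d:trap} and the choice of $\theta$, nothing changes on $\partial\Omega_{7-2t}$. On $\partial\Omega_6$ the new map equals $p^0$, so we can continue it inside by $v$. Since $\varphi=0$ on $\overline B_{\eta_0}$, the replacement does not increase $f_0-S\psi_i$ on the annulus. As $\psi_i$ is affine, (R3) follows from the minimality of $u$.

\subsection{An upper bound for the energy}
Set $V_\rho=\{|\nabla h^0|<\rho\}$ and
\[
r_*=\diam V_{5\beta^3},\qquad\mathcal Z=\bigcup_\pm\{|\nabla h^0-c_\pm|\le10\beta\mu\},\qquad I=\int_{\Omega_6}F_e(Dp^0).
\]
By (R2), the Koebe bounds, \eqref{e:necks} and \eqref{e:cores} apply to $h^0$. In particular $|\mathcal Z|=o(r_*^2)$. Also $|I|\le C$.

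Call a Lipschitz map $v=(v^1,v^2)$ on $\Omega_6$ \emph{admissible} if $v=p^0$ on $\partial\Omega_6$ and $\nabla v^1\in\Sigma_{3\delta}$. For such a map set
\[
z_v(x)=z^0(x)+a_e\big(v^1(x)-\xi_i\cdot x\big),\qquad q_v=\nabla h^0\circ z_v .
\]
Extend $z_v$ by $z^0$ outside $\Omega_6$. If $a_e\neq0$, the map $(z^0)^{-1}\circ z_v$ preserves each line parallel to $M_i^{-1}a_e$, and along it has derivative $J_e(\nabla v^1)/J_e(\xi_i)\ge c$. So $z_v:\Omega_6\to U_6$ is a $C$-bi-Lipschitz homeomorphism, with differential $A_e(\nabla v^1)$.

Write $v^2-Y_e\cdot x-m_e(v^1-\xi_i\cdot x)=w_v\circ z_v$. Then $\zeta_e(Dv)=\nabla w_v\circ z_v$, and $w_v=h^0$ on $\partial U_6$. We change variables and use the equation for $h^0$, together with the fact that $\int N_e(Dv)$ depends only on the boundary values. This gives the calibration identity
\begin{equation}\label{e:calib}
\int_{\Omega_6}L_{e,q_v(x)}(Dv(x))\,dx=I\qquad\text{for every admissible }v .
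\end{equation}

We now build a competitor. By \eqref{e:necks} with $l=1$, there is a disc $B_s(x_0)$ with $z^0(B_s(x_0))\subset V_{2\beta}$ and $V_{10\beta^2}\subset B_{o(s)}(z^0(x_0))$. Let $\phi$ be given by Lemma \ref{l:lens} for this disc, with $b=\xi_j-\xi_i$. Let $v$ be the admissible map with $v^1=\xi_i\cdot x+\phi$ and $w_v=h^0$. Then $\zeta_e(Dv)=q_v$, so $\int F_e(Dv)=I$ by \eqref{e:calib}.

We have $|q_v|<2\beta$ on $B_s(x_0)$. Since $z_v(x_0)=z^0(x_0)$, for large $\nu$ we also have $\nabla v^1=\xi_j$ wherever $|q_v|<10\beta^2$. Thus at almost every point one of the following holds:
\begin{itemize}
\item $\nabla v^1=\xi_i$ and $10\beta^2\le|q_v|<7$;
\item $|\nabla v^1-\xi_i|\le\eta$ and $10\beta^2\le|q_v|\le2\beta$;
\item $\nabla v^1=\xi_j$.
\end{itemize}
In each case Lemma \ref{l:upper} and \eqref{e:match} give $f_0(Dv)\le S\psi_e(\nabla v^1)+F_e(Dv)+2\kappa\mathbf 1_{\mathcal Z}\circ z_v$. Moreover $\int(\psi_e-\psi_i)(\nabla v^1)=0$, because $\nabla v^1$ has mean $\xi_i$. By (R3),
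\begin{equation}\label{e:upper}
\int_{\Omega_6}\big(f_0(Du)-S\psi_i(\nabla u^1)\big)\le I+o(r_*^2).
\end{equation}

\subsection{Truncation}
Extend $u|_{\Omega_6}$ as in (R4). For large $\Lambda$, \eqref{e:crude} and \eqref{e:upper} give $\int_{\R^2}d(Du)\le C/\Lambda$. Since $d(Du)$ vanishes outside $\Omega_{11/2}$, its maximal function is at most $C/\Lambda$ outside $\Omega_6$. Apply Lemma \ref{l:trunc} to both components of $u$. We obtain a Lipschitz map $\bar u$ with
\[
D\bar u\in\Sigma_{2\delta}\times\overline B_{R+\delta},\qquad\bar u=u\text{ outside }\Omega_6,\qquad|\{\bar u\ne u\}|\le C\int d(Du).
\]
On $\{\bar u\neq u\}$, both $|Du-D\bar u|^2$ and the change in $f_1-S\psi_i$ are bounded by $CS(1+d(Du)^2)$. If $\Lambda$ is large in terms of $S$, the penalty in $f_0$ absorbs these terms. From now on $(k,y)$ denotes the components of $\bar u$. Then \eqref{e:upper} yields
\begin{equation}\label{e:upper2}
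\int_{\Omega_6}\big(f_1(D\bar u)-S\psi_i(\nabla k)\big)+\int_{\Omega_6}|Du-D\bar u|^2\le I+o(r_*^2).
\end{equation}

\subsection{A matching lower bound}
We shall apply \eqref{e:calib} to two admissible modifications of $\bar u$.

\medskip

\emph{First modification.} By \eqref{e:crude} and \eqref{e:upper2}, $\int_{\Omega_6}|\nabla k-\xi_i|\le C/S$. Let $k_i$ be $k-\xi_i\cdot x$ minus its mean on $\Omega_4\setminus\Omega_3$. Poincar\'e's inequality and the Lipschitz bound give $|k_i|\le CS^{-1/3}$ on this annulus. Let $\chi$ be a cutoff function equal to $1$ on $\Omega_3$ and to $0$ outside $\Omega_4$, with $|\nabla\chi|\le C$. For large $S$ the map
\[
v=(\xi_i\cdot x+\chi k_i,\ y)
\]
is admissible, and $|q_v-\nabla h\circ z^0|\le\frac14$ on $\overline\Omega_4\setminus\Omega_3$. By (R2) and degree theory,
\[
|q_v|<5\ \text{ on }\Omega_4,\qquad\{|q_v|\le2\}\subset\Omega_3 .
\]

Use \eqref{e:necks} with $l=0$ and $l=2$, the bi-Lipschitz bound for $z_v$, and the rotated gradients of the functions in Lemma \ref{l:lens}. For large $\nu$ we obtain bounded, compactly supported, divergence-free fields $\sigma_1,\sigma_2$ such that
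\begin{itemize}
\item $\sigma_1\in\overline B_\kappa\cup\{S\nabla(\psi_e-\psi_i)\}$; it vanishes where $|q_v|\ge2$ and takes the last value where $|q_v|\le10\beta$;
\item $\sigma_2\in\overline B_\kappa\cup\{S\nabla(\psi_j-\psi_e)\}$; it vanishes where $|q_v|\ge2\beta^2$ and takes the last value where $|q_v|\le10\beta^3$.
\end{itemize}
Define
\[
\ell(x)=S\psi_i(\nabla k)+\sigma_1\cdot(\nabla k-\xi_i)+\sigma_2\cdot(\nabla k-\xi_j).
\]
Then $\int\ell=S\int\psi_i(\nabla k)$. For an admissible map $v'$ put $\mathcal E_{v'}=f_1(D\bar u)-\ell-L_{e,q_{v'}}(Dv')$. By \eqref{e:calib} and \eqref{e:upper2},
\begin{equation}\label{e:excess}
\int_{\Omega_6}\mathcal E_{v'}+\int_{\Omega_6}|Du-D\bar u|^2\le o(r_*^2).
\end{equation}

Write $W_\rho=\{|q_v|<\rho\beta^3\}$. We bound $\mathcal E_v$ from below, region by region. Whenever we use \eqref{e:a}, the base point $Y'$ is the one which corresponds to $q_v(x)$ in \eqref{e:compare}.
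\begin{enumerate}
\item Outside $\Omega_4$ we have $\nabla v^1=\xi_i$, $\ell=S\psi_i(\nabla k)$ and $Y'\in\mathcal P_i$. So $\mathcal E_v\ge0$ by \eqref{e:a}.
\item On $\Omega_4\setminus\Omega_3$ we have $Y'\in\mathcal R_i$, and so
\[
\mathcal E_v\ge c_0S|\nabla k_i|-C|\nabla(\chi k_i)| .
\]
For large $S$ this has nonnegative integral, by Poincar\'e's inequality.
\item On $\Omega_3\setminus W_3$ we have $Dv=D\bar u$, and there are three cases.
\begin{itemize}
\item If $\sigma_1\ne S\nabla(\psi_e-\psi_i)$, then $|\sigma_1|\le\kappa$, $\sigma_2=0$ and $Y'\in\mathcal R_i$. Hence $\mathcal E_v\ge(c_0S-C)|\nabla k-\xi_i|$.
\item If $\sigma_1=S\nabla(\psi_e-\psi_i)$ and $\sigma_2\ne S\nabla(\psi_j-\psi_e)$, then $10\beta^3\le|q_v|\le2$ and $\ell\le S\psi_e(\nabla k)+\kappa\mathbf 1_{\{|q_v|\le2\beta^2\}}|\nabla k-\xi_j|$. Hence $\mathcal E_v\ge0$ by \eqref{e:b}.
\item Otherwise $\ell=S\psi_j(\nabla k)$ and $3\beta^3\le|q_v|\le2\beta^2$. The base point at the vertex $j$ then lies in $\mathcal R_j$, and $\mathcal E_v\ge(c_0S-C)|\nabla k-\xi_j|$. This case covers $W_4\setminus W_3$.
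\end{itemize}
\item On $W_3$ we have $\ell=S\psi_j(\nabla k)$, so $\mathcal E_v\ge-C$ by \eqref{e:crude}.
\end{enumerate}
Since $|W_3|\le Cr_*^2$, these bounds and \eqref{e:excess} show that
\begin{equation}\label{e:second}
\int_{W_4\setminus W_3}|\nabla k-\xi_j|\le Cr_*^2/S .
\end{equation}

\medskip

\emph{Second modification.} Let $k_j$ be $k-\xi_j\cdot x$ minus its mean on $W_4\setminus W_3$. The map $q_v$ identifies this set with a fixed round annulus, scaling lengths by a factor comparable to $1/r_*$. So \eqref{e:second} gives $|k_j|\le CS^{-1/3}r_*$ on it. Let $\hat\chi$ be a cutoff function equal to $1$ on $W_3$ and to $0$ outside $W_4$, with $|\nabla\hat\chi|\le C/r_*$. For large $S$ the map
\[
\hat v=(v^1-\hat\chi k_j,\ y)
\]
is admissible, and $|q_{\hat v}-q_v|\le\beta^3/4$ on $\overline W_4\setminus W_3$. In particular
\begin{equation}\label{e:cover}
B_{2\beta^3}\subset q_{\hat v}(W_3)\subset B_{4\beta^3}.
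\end{equation}

Outside $W_4$ we have $\mathcal E_{\hat v}=\mathcal E_v$, whose integral over that region is nonnegative. On $W_4\setminus W_3$ the base point lies in $\mathcal R_j$, so $\mathcal E_{\hat v}\ge c_0S|\nabla k_j|-C|\nabla((1-\hat\chi)k_j)|$. This again has nonnegative integral.

On $W_3$ we have $\nabla\hat v^1=\xi_j$. Therefore $z_{\hat v}(x)=M_jx+b$ for a constant $b$, and
\[
L_{e,q_{\hat v}}(D\hat v)=L_{j,Y'(x)}(\nabla y),\qquad\text{where }Y'(x):=Y_j+M_j\nabla h^0(M_jx+b).
\]
By \eqref{e:cover}, $Y'(x)\in\mathcal P_j$ unless $z_{\hat v}(x)\in\mathcal Z$. The exceptional set has measure $o(r_*^2)$, and $\mathcal E_{\hat v}\ge-C$ on it by \eqref{e:crude}. On the rest of $W_3$, $\mathcal E_{\hat v}$ dominates the last three terms of \eqref{e:a}. Hence \eqref{e:excess} gives
\begin{equation}\label{e:final}
\int_{W_3\cap\{Y'\in\mathcal O_j\}}\Big(\varphi(\nabla k_j)+\mathbf 1_{\mathcal R_j}(Y')|\nabla k_j|+|\nabla y-Y'|^2\Big)+\int_{\Omega_6}|Du-D\bar u|^2=o(r_*^2).
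\end{equation}

\subsection{The new profiles}
Let $e'$ be an edge leaving $j$. By (H2) and (R2), the function
\[
h'(z)=h^0(\mu^{-1}z+b)-\mu^{-1}c_{e'}\cdot z,
\]
restricted to $\{|\nabla h'|<10\}$, is a model. Let $p'$ be an associated profile of type $e'$, with the additive constant still to be chosen. Then $Dp'=(\xi_j,Y')$. By \eqref{e:cover}, $\Omega'_{10}\subset W_3\subset\Omega_3$. These sets are disjoint for different $e'$, because the discs $B_{10\mu}(c_\pm)$ are. The size $r'$ of $p'$ is at most $\mu$. It is comparable to $r_*$, since the circles $\partial B_{5\beta^3}$ and $\partial B_{8\mu}(c_{e'})$ lie in the same component of $\mathcal A$.

The first domain of integration in \eqref{e:final} contains $\Omega'_9\setminus\Omega'_2$. Using the Lipschitz bound for $\bar u$, we draw the following consequences.
\begin{itemize}
\item $y-(p')^2$ is within $o(r')$ of a constant on $\Omega'_8\setminus\Omega'_4$.
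\item $k_j$ is within $o(r')$ of a constant $\bar c$ on $\Omega'_8\setminus\Omega'_7$, where $Y'\in\mathcal R_j$.
\item Along a curve in $\Omega'_8\setminus\Omega'_4$ of length $l\le Cr'$, the function $k_j$ varies by at most $\eta_0l+o(r')$. Indeed, its mollification at a suitable scale $o(r')$ has gradient bounded by $\eta_0+o(1)$.
\item $u-\bar u$ is within $o(r')$ of a constant on $\Omega'_8\setminus\Omega'_4$. Indeed, the mean of $|Du-D\bar u|^2$ on $\Omega_9'$ is $o(1)$. By \eqref{e:growth} and \cite{GG}, the mean of $|Du|^s$ on $\Omega'_8$ is then at most $C'$ for some $s>2$ independent of $\nu$, and we can interpolate.
\end{itemize}
The second and third items and the choice of $t$ give
\[
|k_j-\bar c|\le C\eta_0r'+o(r')\ \text{ on }\Omega'_8\setminus\Omega'_4,\qquad|k_j-\bar c|\le\tfrac14\theta\eta_0r'+o(r')\ \text{ on }\partial\Omega'_{7-2t}.
\]
We take $\eta_0$ with $C\eta_0\le\eps/4$, and finally $\nu$ large. With the appropriate additive constant, $p'$ then strictly traps $u$. \qed

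\section{Some open questions}\label{s:questions}

By \cite{KM,DKMS}, for each fixed smooth strongly polyconvex integrand with bounded Hessian the singular set of a planar minimizer has dimension less than $2$. The necks make our Cantor sets very sparse.

\begin{Que}
What is the supremum of the dimensions of singular sets of minimizers when $m=n=2$?
\end{Que}

The two components play very different roles in our construction, whereas the energies of elasticity are invariant under rotations of the target.

\begin{Que}
Are minimizers smooth if $m=n=2$ and the strongly polyconvex integrand is frame-indifferent?
\end{Que}

Finally, \cite{DDKT} relates polyconvex energies of maps to geometric energies of their graphs. We have only compared our minimizers with other graphs.

\begin{Que}
Is there an open set of smooth uniformly elliptic integrands on the two-planes of $\R^4$ for which minimizing integral currents have singular sets of positive dimension?
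\end{Que}

\appendix

\section{Proof of Lemma \ref{l:lip}}

Here all constants depend only on $L$. We have $c|X|^2-C\eta_0^2\le g(X)\le C|X|^2$. By Caccioppoli's inequality and Gehring's lemma \cite{GG}, there is $p>2$ such that
\begin{equation}\label{e:gehring}
\fint_{B_{3r/4}}|Du|^2\le C\eps'^2,\qquad\fint_B|Du|^p\le C\Big(\eta_0^2+\fint_{2B}|Du|^2\Big)^{p/2}\quad\text{if }2B\subset B_r .
\end{equation}
Let $E=\{|Du|\ge1/L\}$. Let $s<1/L$ be a small number, to be fixed below, and take $\eps_0$ much smaller than $s$.

\medskip

\emph{Step 1.} If $2B\subset B_r$ and $\fint_{2B}|Du|^2\le cs^2$, then
\begin{equation}\label{e:level}
\int_{B\cap E}|Du|^2\le Cs^{p-2}\int_{2B\cap\{|Du|>s/2\}}|Du|^2 .
\end{equation}
Indeed, around almost every point of $B\cap E$ take the largest ball $B'$, of radius at most that of $B$, with $\fint_{B'}|Du|^2=s^2$. If $c$ is small, then $10B'\subset2B$ and $\fint_{10B'}|Du|^2\le s^2$. By \eqref{e:gehring},
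\[
\int_{5B'\cap E}|Du|^2\le Cs^p|B'|,\qquad\text{while}\qquad s^2|B'|\le\frac43\int_{B'\cap\{|Du|>s/2\}}|Du|^2 .
\]
Vitali's covering lemma gives \eqref{e:level}.

\medskip

\emph{Step 2.} Let $u^0$ minimize $\int_BG$ with the boundary values of $u$, and set $V=DG(Du)$ and $V^0=DG(Du^0)$. Compare $u$ with $u+\tau(u^0-u)$ and let $\tau\downarrow0$. This gives
\[
\int_BV\cdot(Du-Du^0)\le C\int_{B\cap E}|Du||Du-Du^0| .
\]
Moreover $\int_BV^0\cdot(Du-Du^0)=0$. Since $G$ is convex with Lipschitz gradient, $|V-V^0|^2\le C(V-V^0)\cdot(Du-Du^0)$. Finally $|Du-Du^0|\le C|V-V^0|+2\eta_0$, and $\eta_0\le|Du|$ on $E$. Therefore
\begin{equation}\label{e:comp}
\int_B|V-V^0|^2\le C\int_{B\cap E}|Du|^2 .
\end{equation}

For $\lambda\ge\eta_0$, each row $V_l^0$ of $V^0$ satisfies
\begin{equation}\label{e:sub}
\sup_{\frac12B}|V_l^0|\le\lambda+C\Big(\fint_B(|V_l^0|-\lambda)_+^2\Big)^{1/2}.
\end{equation}
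For the second row this holds because it solves an elliptic equation with constant coefficients. For the first, note that $(|D\varphi(\xi)|-\lambda)_+=(|\xi|-\lambda-\eta_0)_+$, and that the eigenvalues of $D^2\varphi$ lie in $[\frac12,1]$ for $|\xi|\ge2\eta_0$. Approximate $\varphi$ by smooth uniformly convex functions whose Hessians have eigenvalues in $[\frac14,2]$ on that region. For the corresponding minimizers $k$, the function $(|\nabla k|-\lambda-\eta_0)_+$ is a subsolution of a linear equation with these ellipticity bounds. So it obeys the local maximum principle \cite[Theorem 8.17]{GiT}. These minimizers form a minimizing sequence for $\int\varphi$, and hence $D\varphi(\nabla k)\to V_1^0$ in $L^2$. This proves \eqref{e:sub}.

\medskip

\emph{Step 3.} Let $x\in B_{r/2}$ be a Lebesgue point of $V$, and let $B^j$ be the ball of centre $x$ and radius $4^{-j-1}r$. Define
\[
\lambda_0=\eps',\qquad m_j=\sum_{l=1}^2\fint_{B^j}(|V_l|-\lambda_j)_+^2,\qquad\lambda_{j+1}=\lambda_j+C_2\sqrt{m_j},
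\]
where $C_2$ is a large constant. By \eqref{e:gehring}, $m_0\le C\eps'^2$.

Suppose that $\lambda_j+\sqrt{m_j}\le c's$ for a small $c'$. Then Step 1 applies with $2B=B^j$, and $|Du|\le C\sum_l(|V_l|-\lambda_j)_+$ wherever $|Du|>s/2$. By \eqref{e:level} and \eqref{e:comp},
\[
\fint_B|V-V^0|^2\le Cs^{p-2}m_j .
\]
Now \eqref{e:sub} gives $|V_l^0|\le\lambda_{j+1}$ on $B^{j+1}$. Consequently $m_{j+1}\le Cs^{p-2}m_j$, and we fix $s$ so that this is at most $m_j/4$.

If $\eps_0$ is small enough, induction yields $m_j\le4^{-j}m_0$ and $\lambda_j+\sqrt{m_j}\le C\eps'\le c's$ for all $j$. Thus $|V(x)|\le C\eps'$. Since $|Du|\le C|V|+\eta_0$, the lemma follows. \qed

\end{document}
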